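\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{eg}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{notation}[thm]{Notation}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\tJ}{\widetilde{J}}
\newcommand{\pol}{\beta^{\mathrm{pol}}}
\newcommand{\kr}[1]{\langle #1 \rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ffi}{\varphi}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
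\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}

\title{Largest Betti Tables of Gorenstein Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that among all graded Gorenstein rings of codimension four with a given $h$-vector there is one whose Betti table is largest in every entry, and that the other Betti tables arise from it by consecutive cancellations. It is the table that Migliore and Nagel obtained from a simplicial polytope. Neither a Lefschetz property nor a restriction on the characteristic is needed. The result is optimal: in codimension five we give the $h$-vector of a simplicial polytope for which there is no largest Gorenstein Betti table.
\end{abstract}

\maketitle


\section{Introduction}

Boij-S\"oderberg theory describes the cone spanned by the Betti tables of graded modules (see \cite{BS}, \cite{ES}), but it does not say which tables belong to rings. For quotients of a polynomial ring, the basic constraint is the theorem of Bigatti, Hulett, and Pardue (\cite{Bi}, \cite{Hu}, \cite{P}): among those with a given Hilbert function there is one whose Betti table is largest in every entry. The aim of this paper is to decide when the same is true within the class of Gorenstein rings. We show that it is true for all $h$-vectors if and only if the codimension is at most four.

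The candidate for the largest table comes from polytopes. Extending work of Geramita, Harima, and Shin \cite{GHS}, Migliore and Nagel \cite{MN} associated an explicit table $\pol(h)$ to the $h$-vector $h$ of any simplicial polytope. They proved that it is attained, and that it bounds the Betti table of each Gorenstein ring with $h$-vector $h$ \emph{that has the weak Lefschetz property}. Nagel and Sturgeon \cite{NS} found the Boij-S\"oderberg decompositions of a family of these tables. To recognize their tables from the $h$-vector, they need the same hypothesis. In codimension three the structure theorem of Buchsbaum and Eisenbud makes it superfluous (see \cite{D}). In codimension four there is no description of that kind, and the weak Lefschetz property can fail even in characteristic zero (see \cite{Ik}).

In Section \ref{sec:four} we prove that $\pol(h)$ bounds the Betti table of \emph{every} Gorenstein ring of codimension four with $h$-vector $h$ (see Theorem \ref{thm:main}). For this to make sense, $h$ has to be the $h$-vector of a polytope, that is, an SI-sequence. The results in \cite{IS} and \cite{MNZ} (see also \cite{SS}) give this only for ideals of small initial degree, so we derive it in the course of the proof. As applications, we obtain the sharp bound on the number of generators of a Gorenstein ideal of codimension four in terms of its regularity (see Corollary \ref{cor:total}), and we show that in this codimension the Boij-S\"oderberg decompositions of \cite{NS} are forced by the $h$-vector without any Lefschetz hypothesis (see Corollary \ref{cor:BS}).

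In Section \ref{sec:five} we turn to codimension five. There the bound $\pol(h)$ fails, and no other Betti table can take its place: we exhibit an SI-sequence for which the set of Gorenstein Betti tables has no largest element (see Theorem \ref{thm:five}).

The tools are developed in Sections \ref{sec:width} and \ref{sec:inverse}. Instead of multiplying by one general linear form, we let all linear forms act at once, and we split two consecutive components of the ring into a shrinking and an expanding part. In Section \ref{sec:width} we bound the contribution of either part to the Betti numbers by an invariant of linear systems on $\PP^3$, which we call the width (see Proposition \ref{prop:key}). In Section \ref{sec:inverse} we use duality to bound the width in terms of the Hilbert function (see Proposition \ref{prop:inverse}). Notation and the results that we quote are collected in Section \ref{sec:prelim}.


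\section{Polytopal tables, inverse systems, and Kronecker modules}
\label{sec:prelim}

Let $K$ be an infinite field of any characteristic. For a graded module $M$ over a standard graded polynomial ring over $K$, we write $h_M(j) = \dim_K M_j$ and $\beta_{i,j}(M) = \dim_K \Tor_i(M,K)_j$. The first difference of a function $h$ is $\Delta h(j) = h(j) - h(j-1)$.

By a Gorenstein ring of codimension $c$ we mean a Gorenstein quotient $A$ of such a polynomial ring by a homogeneous ideal of height $c$. Its Betti numbers and its $h$-vector $h = (h_0,\ldots,h_s)$ do not change under field extension or artinian reduction. When proving restrictions on them, we therefore assume that $K$ is algebraically closed and that $A$ is an artinian quotient of a polynomial ring in $c$ variables. Then $h_j = h_A(j) = h_A(s-j)$ and $\beta_{i,j}(A) = \beta_{c-i,s+c-j}(A)$.

\begin{dfn}
Let $h = (1,h_1,\ldots,h_s)$ be symmetric with $h_1 \le c$. Put $g_j = h_j - h_{j-1}$ if $0 \le j \le s/2$, and $g_j = 0$ otherwise. Then $h$ is an \emph{SI-sequence} if $g$ is the Hilbert function of $S/\fa$ for a lexsegment ideal $\fa$ of $S = K[y_1,\ldots,y_{c-1}]$. In this case the \emph{polytopal table} of $h$ in codimension $c$ has the entries
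\[
\pol_{i,j}(h) = \beta_{i,j}(S/\fa) + \beta_{c-i,\,s+c-j}(S/\fa).
\]
\end{dfn}

The name is explained by the following result.

\begin{thm}[{\cite[Theorems 8.13 and 9.6]{MN}}]
\label{thm:MN}
For each SI-sequence $h$ with $h_1 \le c$, there is a Gorenstein ring of codimension $c$ with $h$-vector $h$ and Betti table $\pol(h)$. If $h_1 = c$ and $K$ has characteristic zero, one can take the Stanley-Reisner ring of the boundary complex of a simplicial polytope.
\end{thm}

From now on let $R = K[x_1,\ldots,x_4]$. Put $D_m = \Hom_K(R_m,K)$ and $D = \bigoplus_m D_m$. The ring $R$ acts on $D$ by $(u \circ F)(v) = F(uv)$. Orthogonal complements refer to the pairing of $R_m$ and $D_m$. By Macaulay duality, the artinian Gorenstein quotients of $R$ with socle degree $s$ are the rings $R/\Ann F$ with $0 \ne F \in D_s$.

\begin{dfn}
A \emph{Kronecker module} is a pair $T = (T_0,T_1)$ of finite-dimensional vector spaces with a bilinear map $R_1 \times T_0 \to T_1$. Put $\Delta(T) = \dim T_1 - \dim T_0$. We say that $T$ is \emph{expanding} if $\Delta \ge 0$ on all its submodules, and \emph{shrinking} if $\Delta \le 0$ on all its quotients. A submodule $U \subset T$ is \emph{critical} if $\Delta(U)$ is as small as possible.
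\end{dfn}

A graded module $M$ gives Kronecker modules $M\kr{j} = (M_{j-1},M_j)$. The dual of $T$ is $T^* = (T_1^*,T_0^*)$, so that $R\kr{m}^* = (D_m,D_{m-1})$. Note that $T$ is shrinking if and only if $T^*$ is expanding. Submodules and extensions of expanding modules are expanding. If some linear form acts injectively on $T$, then $T$ is expanding, and if some linear form acts surjectively, then $T$ is shrinking.

The next lemma is the usual Harder-Narasimhan argument for quiver representations.

\begin{lem}
\label{lem:critical}
Let $T$ be a Kronecker module.
\begin{itemize}
\item[(a)] If $U \subset T$ is critical, then $U$ is shrinking and $T/U$ is expanding.
\item[(b)] There is a smallest critical submodule. Every morphism from it to an expanding module is zero.
\item[(c)] There is a largest critical submodule. It contains every shrinking submodule.
\end{itemize}
\end{lem}

\begin{proof}
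Claim (a) follows from the additivity of $\Delta$. The identity $\Delta(U \cap U') + \Delta(U+U') = \Delta(U) + \Delta(U')$ shows that sums and intersections of critical submodules are critical. Every non-zero quotient of the smallest one has $\Delta < 0$, which gives (b). If $U$ is critical and $U'$ is shrinking, then $\Delta(U+U') \le \Delta(U)$, which gives (c).
\end{proof}

An expanding module need not admit an injective linear form. It does admit one with matrix coefficients.

\begin{thm}[{\cite[Theorem 1.5]{IQS}}]
\label{thm:blow-up}
If $T$ is expanding, then there are $n \ge 1$ and $n \times n$ matrices $C_1,\ldots,C_4$ over $K$ such that $\sum_k x_k C_k \colon T_0^n \to T_1^n$ is injective.
\end{thm}

The result is stated in \cite{IQS} for square matrices. To obtain the above form, add to $T_0$ a space of dimension $\Delta(T)$ on which $R_1$ acts trivially. As injectivity is an open condition, we may assume that $C_4$ is invertible.

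We will read off Betti numbers from the following invariant.

\begin{notation}
For a Kronecker module $T$, put
\[
T^\flat = \{\ffi \in \Hom_K(R_1,T_0) : x \ffi(y) = y \ffi(x) \text{ for all } x,y \in R_1\}
\]
and $\nu(T) = \dim T_1 - 2 \dim T_0 + \dim T^\flat$.
\end{notation}

Since $T \mapsto T^\flat$ is left exact, each submodule $U \subset T$ satisfies
\begin{equation}
\label{eq:subadd}
\nu(T) \le \nu(U) + \nu(T/U).
\end{equation}
The space $M\kr{j}^\flat$ consists of the cycles in the middle of the Koszul complex $\bigwedge^4 R_1 \otimes M_{j-2} \to \bigwedge^3 R_1 \otimes M_{j-1} \to \bigwedge^2 R_1 \otimes M_j$. Hence, if $M$ has no socle in degree $j-2$, then
\begin{equation}
\label{eq:nu-Betti}
\nu(M\kr{j}) = \Delta^2 h_M(j) + \beta_{3,j+2}(M).
\end{equation}
If $m \ge 0$ and $U \subset (D_m,D_{m-1})$, then $U^\flat$ consists of functionals on $R_1 \otimes R_m$ that vanish on the Koszul relations, and so
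\begin{equation}
\label{eq:flat-dual}
U^\flat = (R_1 \cdot U_0^\perp)^\perp \subset D_{m+1}.
\end{equation}

Finally, we recall a weak form of Macaulay's bound.

\begin{lem}
\label{lem:ratio}
Let $M$ be a graded module over a polynomial ring in $r$ variables that is finitely generated in degree $b$. Then $h_M(b+u)/\binom{u+r-1}{r-1}$ is non-increasing for $u \ge 0$.
\end{lem}

\begin{proof}
Passing to an initial module, we may assume that $b = 0$ and that $M$ is a quotient by a monomial ideal. Give each pair $(\mu, x_k\mu)$ of standard monomials of degrees $u$ and $u+1$ the exponent of $x_k$ in $x_k \mu$ as its weight. Summing the weights in two ways yields $(u+1)\, h_M(u+1) \le (u+r)\, h_M(u)$.
\end{proof}


\section{The width of a linear system}
\label{sec:width}

The goal of this section is to bound $\nu$ on expanding and on shrinking modules.

For a coherent sheaf $\cG$ on $\PP^3$ or $\PP^2$, put
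\[
\lambda(\cG) = \rk \cG + \deg \cG = \deg \cG(1),
\]
where $\deg$ denotes the first Chern class. This function is additive, and $\lambda(\cG) \ge 0$ if $\cG(1)$ is generically generated by global sections, for example, if $\cG$ is a torsion sheaf. If $\cG$ is torsion-free, then so are its restrictions $\cG_H$ and $\cG_L$ to a general plane $H$ and a general line $L$ (see \cite[Corollary 1.1.14]{HL}). If $\cG$ is also globally generated, then $h^0(\cG_L) = \lambda(\cG)$.

\begin{dfn}
Let $\cF$ be a torsion-free sheaf on $\PP^3$, and let $V \subset H^0(\cF)$ be a subspace. A \emph{model} of $V$ is a torsion-free quotient $\cE$ of $V \otimes \cO$ such that the evaluation map $V \otimes \cO \to \cF$ factors through $\cE$, and such that each relation $\sum_k x_k v_k = 0$ in $H^0(\cF(1))$ with $v_k \in V$ also holds in $H^0(\cE(1))$. The \emph{width} $\delta(V)$ is the least value of $\lambda$ on a model of $V$.
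\end{dfn}

Note that $\delta(V) = 0$ only if $V = 0$.

\begin{lem}
\label{lem:width}
Let $V \subset H^0(\cF)$ be as above.
\begin{itemize}
\item[(a)] If the evaluation map factors through a sheaf $\cG$ that is generically generated by global sections, then $\delta(V) \le \lambda(\cG)$. In particular, $\delta(V) \le \delta(V')$ if $V \subset V'$, and $\delta(V) \le j+1$ if $V \subset R_j$.
\item[(b)] Let $\cE$ be a model of $V$. For all $u \ge 0$, the sections $v \in H^0(\cF(-u))$ with $R_u v \subset V$ lift to $H^0(\cE(-u))$, linearly and compatibly with multiplication.
\item[(c)] If $V$ generates a subsheaf of rank $r$, then $\delta(R_1 V) \ge \delta(V) + r$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Replace $\cG$ by the image of $V \otimes \cO$, divide by the subsheaf generated by the linear relations, and then divide by the torsion. This gives a model. Each step removes a sheaf with $\lambda \ge 0$.

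(b) For $u = 0$, the lift $\tilde v$ is given. For $u \ge 1$ and $x,y \in R_1$, we have $y \cdot \widetilde{xv} = x \cdot \widetilde{yv}$, by the definition of a model if $u = 1$ and by induction otherwise. Hence the local sections $\widetilde{xv}/x$ glue to the desired section $\tilde v$.

(c) Let $\cE$ be a model of $R_1 V$. By (b), the space $V$ lifts to $H^0(\cE(-1))$, and it generates $\cE(-1)$. Thus (a) gives $\lambda(\cE) = \lambda(\cE(-1)) + \rk \cE \ge \delta(V) + r$.
\end{proof}

\begin{eg}
If the forms in $V \subset R_j$ have a common factor of degree $a$, then $\delta(V) \le j+1-a$. If they lie in an ideal generated by two forms of degrees $a, a' \le j$, then $\delta(V) \le (j+1-a) + (j+1-a')$. The latter bound can be less than $j+1$ although there is no common factor.
\end{eg}

The following estimate is the main result of this section.

\begin{prop}
\label{prop:key}
Let $\cF$ be a torsion-free sheaf on $\PP^3$, and put $\Gamma = \bigoplus_i H^0(\cF(i))$. Let $P \subset \Gamma\kr{j}$ be a submodule such that $T = \Gamma\kr{j}/P$ is expanding. Then
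\[
\nu(T) \le \Delta^2 h_\Gamma(j) - \delta(P_1).
\]
\end{prop}

\begin{proof}
Let $\ell, \ell'$ be general linear forms, and put $H = \{\ell = 0\}$ and $L = \{\ell = \ell' = 0\}$. Let $\Phi$ be the space of linear maps $\ffi \colon R_1 \to \Gamma_{j-1}$ such that
\[
\ffi[x,y] := x \ffi(y) - y \ffi(x) \in P_1 \quad \text{for all } x,y \in R_1.
\]
Its dimension is $\dim T^\flat + 4 \dim P_0$. The maps $x \mapsto xu + \ffi_0(x)$, where $u \in \Gamma_{j-2}$ and $\ffi_0 \in \Hom_K(R_1/K\ell, P_0)$, form a subspace $\Phi'$ of dimension $h_\Gamma(j-2) + 3 \dim P_0$. The rule $x \cdot \ffi = \ffi[x,\ell]$ defines a Kronecker module
\[
Q = (\Phi/\Phi',\ P_1/\ell P_0),
\]
and counting dimensions gives $\Delta(Q) = \Delta^2 h_\Gamma(j) - \nu(T)$. So we have to show $\Delta(Q) \ge \delta(P_1)$.

First, we claim that $Q$ is expanding. Sending $\ffi$ to $\ffi(\ell)$ defines a morphism $Q \to (\Gamma/\ell\Gamma)\kr{j}$. Its target is expanding because $\cF_H$ is torsion-free, so that $\ell'$ acts injectively. Let $Z$ be its kernel. The elements of $Z_0$ are represented by maps $\ffi$ with $\ffi(\ell) = 0$, which are unique modulo $\Hom_K(R_1/K\ell,P_0)$. Thus $Z_0$ embeds in $T^\flat$. Division by $-\ell$ embeds $Z_1 = (P_1 \cap \ell\Gamma)/\ell P_0$ in $T_0$. In this way $Z$ becomes a submodule of $(T^\flat,T_0)$, where $x$ acts by $\ffi \mapsto \ffi(x)$. The latter is a submodule of $\Hom_K(R_1,T) \cong T^4$, as no non-zero element of $T_0$ is annihilated by $R_1$. Hence $Z$ is expanding, and so is $Q$.

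Second, let $\cC$ be the quotient of $P_1 \otimes \cO$ by the subsheaf generated by the linear relations, and let $\cE$ be $\cC$ modulo torsion. Then $\cE$ is a model of $P_1$. The kernel of $P_1 \otimes \cO_L \to \cC_L$ is a quotient of a sum of copies of $\cO_L(-1)$, and the kernel of $\cC_L \to \cE_L$ has finite length. Neither has first cohomology. Therefore $P_1 \to H^0(\cE_L)$ is surjective.

For $\ffi \in \Phi$, the linear relation
\[
y\, \ffi[x,\ell] - x\, \ffi[y,\ell] = \ell\, \ffi[x,y]
\]
holds in $H^0(\cE(1))$. Thus the local sections $\ffi[x,\ell]/x$ glue on $H$ to a section of $\cE_H(-1)$. By Lemma \ref{lem:width}(b), the space $\ell P_0$ maps to zero in $H^0(\cE_H)$. We obtain a morphism
\[
Q \longrightarrow \big(H^0(\cE_H(-1)),\ H^0(\cE_H)\big).
\]
Let $Q'$ be its image. Since $Q$ is expanding and $\ell'$ acts injectively on $Q'$, we conclude that
\[
\Delta(Q) \ge \Delta(Q') = \dim Q'_1/\ell' Q'_0 \ge h^0(\cE_L) = \lambda(\cE) \ge \delta(P_1). \qedhere
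\]
\end{proof}

\begin{notation}
For a graded submodule $J$ of a module $\Gamma$ as above, put
\[
\psi_J(j) = \min \{ \Delta(P) : J\kr{j} \subset P \subset \Gamma\kr{j} \},
\]
where $P$ runs through Kronecker submodules. If $J$ is an ideal, we take $\Gamma = R$.
\end{notation}

Thus $\psi_J(j) \le \Delta h_J(j)$, with equality if $(\Gamma/J)\kr{j}$ is expanding.

\begin{cor}
\label{cor:key}
\begin{itemize}
\item[(a)] For each $j$, one has $\psi_J(j) - \psi_J(j-1) \ge \delta(J_j)$.
\item[(b)] If $m \ge 0$ and $U \subset (D_m,D_{m-1})$ is shrinking, then $\nu(U) \le m + 2 - \delta(R_1 \cdot U_0^\perp)$.
\end{itemize}
\end{cor}

\begin{proof}
(a) Choose $P \supset J\kr{j}$ with $\Delta(P) = \psi_J(j)$. Then $T = \Gamma\kr{j}/P$ is expanding by Lemma \ref{lem:critical}(a). The space $P_{-1} = \{u \in \Gamma_{j-2} : R_1 u \subset P_0\}$ contains $J_{j-2}$, and $\Gamma_{j-2}/P_{-1}$ embeds in $T^\flat$. Hence
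\begin{align*}
\psi_J(j) - \psi_J(j-1) & \ge \dim P_1 - 2 \dim P_0 + \dim P_{-1} \\
& \ge \Delta^2 h_\Gamma(j) - \nu(T) \ \ge\ \delta(P_1) \ \ge\ \delta(J_j).
\end{align*}

(b) Let $\fb$ be the ideal generated by $U_1^\perp$ and $U_0^\perp$. Then $(R/\fb)\kr{m} = U^*$ is expanding. By Equation \eqref{eq:flat-dual},
\[
\nu(U) = \Delta^2 h_{R/\fb}(m+1) = m+2 - \Delta h_\fb(m+1) + \Delta h_\fb(m) \le m+2 - \psi_\fb(m+1) + \psi_\fb(m).
\]
Now apply (a).
\end{proof}

We also need to know that a sheaf has few sections unless it contains a line bundle of large degree.

\begin{lem}
\label{lem:sections}
Let $\cF$ be a torsion-free sheaf on $\PP^3$ that is generically generated by global sections. Write $\cF_L = \bigoplus_k \cO_L(a_k - 1)$ for a general line $L$, so that $a_k \ge 1$ and $\sum_k a_k = \lambda(\cF)$.
\begin{itemize}
\item[(a)] If $v \ge -1$, then $h^0(\cF(v)) \le \sum_k \binom{a_k+v+2}{3}$.
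\item[(b)] Assume that $\cF$ is reflexive and not zero. Put $p = \lfloor \frac{2}{3} \lambda(\cF) \rfloor$ and $q = \lambda(\cF) - p$. If $H^0(\cF(-p)) = 0$, then $q \le p \le 2q$ and
\[
h^0(\cF) - h^0(\cF(-1)) \le \binom{p+1}{2} + \binom{q+1}{2}, \qquad h^0(\cF(-1)) \le \frac{p^3+q^3}{6}.
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) The sheaf $\cF$ is locally free along $L$. Filtering its sections by their order of vanishing along $L$ gives $h^0(\cF(v)) \le \sum_{u \ge 0} (u+1)\, h^0(\cF_L(v-u))$, which is the stated bound.

(b) Since $H^0(\cF) \ne 0$, we have $p \ge 1$. Thus $\lambda(\cF) \ge 2$, which implies $q \le p \le 2q$.

We claim that $H^0(\cF_H(-p)) = 0$ for a general plane $H$. Otherwise, by base change, there are non-zero sections $\sigma_H \in H^0(\cF_H(-p))$ that depend algebraically on $H$ in a dense open set of planes. At most one $a_k$ exceeds $p$, so all sections of $\cF_L(-p)$ on a general line lie in one line subbundle. Taking $L = H \cap H'$, we see that $\sigma_H(x)$ and $\sigma_{H'}(x)$ are proportional for a general point $x$ and general planes $H,H'$ through $x$. The incidence variety of points and planes is a projective bundle over $\PP^3$. Hence the lines spanned by the vectors $\sigma_H(x)$ define a saturated subsheaf $\cL \subset \cF$ of rank one. It is reflexive, and thus a line bundle. For general $H$, the sheaf $(\cF/\cL)_H$ is torsion-free, so $\sigma_H$ is a section of $\cL_H(-p)$. This gives $\deg \cL \ge p$, contrary to the hypothesis.

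Fix a general plane $H$. Then $\cF_H$ is locally free and generically generated by global sections. For $u \ge 0$, let $\cG_u \subset \cF_H(-u)$ be the subsheaf generated by all global sections. Restricting to a general line in $H$, we get
\[
h^0(\cF_H(-u)) - h^0(\cF_H(-u-1)) \le \lambda(\cG_u).
\]
If $\rk \cG_u \ge 2$, then $\lambda(\cG_u) \le \lambda(\cG_u(u)) - 2u \le p+q-2u$. If $\rk \cG_u = 1$, then its reflexive hull is a line bundle of degree less than $p-u$ by the claim, so $\lambda(\cG_u) \le p-u$. In all cases $\lambda(\cG_u) \le \max\{p-u,0\} + \max\{q-u,0\}$. Summing gives
\[
h^0(\cF(-u)) - h^0(\cF(-u-1)) \le h^0(\cF_H(-u)) \le \binom{p-u+1}{2} + \binom{q-u+1}{2},
\]
where binomial coefficients with negative top entry are zero. The case $u=0$ and the sum over $u \ge 1$ yield the two inequalities.
\end{proof}

\begin{rmk}
The restriction of syzygy sheaves to general lines was applied to Lefschetz properties in \cite{HMNW} and \cite{BK}. The gluing of the sections $\sigma_H$ imitates the descent step in the theorem of Grauert and M\"ulich (see \cite[Section 3.1]{HL}). It involves no differentiation, and so it works in every characteristic.
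\end{rmk}


\section{Shrinking inverse systems}
\label{sec:inverse}

In this section we relate the width to the Hilbert function of a Gorenstein ring $R/\Ann F$. We are interested in shrinking spaces $W$ of derivatives of $F$. However, the proof passes from $F$ to one of its derivatives, and this loses a part of $W$. So we allow $W$ to stick out of $R \circ F$, at the cost of an error term.

\begin{prop}
\label{prop:inverse}
Let $m \ge 0$, and let $W \subset D_m$ be a subspace such that $(W, R_1 \circ W)$ is shrinking. Let $F \in D_s$, where $s$ is any integer and $F$ may be zero. Put
\begin{align*}
d & = \dim W - \dim (R_1 \circ W), \\
w & = \dim W - \dim (W \cap R \circ F), \\
J & = \{u \in R : u \circ F \in R \circ W\}.
\end{align*}
Let $b$ be an integer such that $\max\{0,s+1-m\} \le b \le m+1$ and $\delta := \delta(J_b) \le m+1$. Then
\[
\psi_J(b) + d \le \binom{\delta+1}{2} + \frac{6w}{m-b+3}.
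\]
\end{prop}

\begin{proof}
We keep $W$ fixed and use induction on $b$. Put $M = R \circ W$ and $X = R/\Ann W$. Then $X_j$ is dual to $M_j$, and $d = \Delta h_X(m)$. Note that $W \cap R \circ F = J_{s-m} \circ F$ and $s - m \le b-1$. We distinguish three cases.
\smallskip

\emph{Case 1: $\delta = b+1$.} Then $b \le m$. Since $X\kr{m}$ is expanding, Theorem \ref{thm:blow-up} provides an operator $\Lambda = \sum_k x_k C_k$ with $C_4$ invertible that is injective on $X_{m-1}^n$. As $X$ has no socle below degree $m$, the operator $\Lambda$ is also injective in all lower degrees. Hence the Hilbert function of every submodule of $X$ is non-decreasing up to degree $m$. By duality, the same is true for every quotient of $M$.

Let $J'$ be the ideal generated by the elements of $J$ of degree at most $b$, and put $N = J'X$. We claim that
\begin{equation}
\label{eq:2w}
h_N(m) - h_N(b-1) \le 2w.
\end{equation}
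Put $I = \Ann F$. Since $I_m^\perp = (R \circ F)_m$, we have $h_{IX}(m) = w$. The module $Y = JX/IX$ is a quotient of $J/I \cong M \cap R \circ F$. So there is a submodule $Z$ with $Y_j \cong \big((M \cap R \circ F)/Z\big)_{s-j}$ for all $j$. It follows that
\[
h_Y(m) \le \dim (M/Z)_{s-m} \le \dim (M/Z)_m = w + h_Y(s-m).
\]
Therefore
\[
h_N(m) \le h_{JX}(m) \le 2w + h_{JX}(s-m) \le 2w + h_{JX}(b-1) = 2w + h_N(b-1),
\]
as claimed.

The module $N^n/\Lambda N^n$ has Hilbert function $n\, \Delta h_N$ up to degree $m$. Since $C_4$ is invertible, its part of degree at least $b$ is generated in degree $b$ over $K[x_1,x_2,x_3]$. Thus Lemma \ref{lem:ratio} gives
\[
h_N(m) - h_N(b-1) \ge \Delta h_N(m) \sum_{j=b}^m \frac{\binom{j-b+2}{2}}{\binom{m-b+2}{2}} = \frac{m-b+3}{3}\, \Delta h_N(m).
\]
Together with Inequality \eqref{eq:2w}, this shows $\Delta h_N(m) \le 6w/(m-b+3)$.

By Lemma \ref{lem:width}, we have $\delta(J'_j) = j+1$ for all $j \ge b$. As $X/N$ is a quotient of $R/J'$, Corollary \ref{cor:key}(a) yields
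\[
\Delta h_{X/N}(m) \le \binom{m+2}{2} - \psi_{J'}(m) \le \binom{b+2}{2} - \psi_J(b).
\]
Adding the bounds for $N$ and $X/N$ proves the assertion in this case.
\smallskip

From now on assume $\delta \le b$. Lemma \ref{lem:ratio}, applied to $X$, shows
\begin{equation}
\label{eq:d-bound}
d \le \frac{3 \dim W}{m+3} \le \frac{3\,(w + h_J(b-1))}{m+3} \le \frac{6w}{m-b+3} + \frac{3\, h_J(b-1)}{m+3}.
\end{equation}
This suffices if $\delta = 0$, as then $J\kr{b} = 0$. Otherwise, let $\cF$ be the reflexive hull of a model of $J_b$ that computes the width. Then $\lambda(\cF) = \delta$. Put $\Gamma = \bigoplus_j H^0(\cF(j-b))$, and let $\pi \colon \Gamma \to R$ be induced by $\cF \to \cO(b)$. Let $\tJ \subset \Gamma$ be generated by the lifts of the spaces $J_j$ with $j \le b$ that are given by Lemma \ref{lem:width}(b). Then $\pi(\tJ) \subset J$, and $\pi$ identifies $\tJ_j$ with $J_j$ if $j \le b$. As $\Gamma\kr{b}$ is expanding, each of its submodules $P$ satisfies $\Delta(\pi(P)) \le \Delta(P)$. Hence
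\begin{equation}
\label{eq:lift}
\psi_J(b) \le \psi_{\tJ}(b) \le \Delta h_\Gamma(b).
\end{equation}
Put $p = \lfloor 2\delta/3 \rfloor$ and $q = \delta - p$.
\smallskip

\emph{Case 2: $H^0(\cF(-p)) = 0$.} Since $m+3 \ge p+q$, Lemma \ref{lem:sections}(b) gives
\[
\frac{3\, h_J(b-1)}{m+3} \le \frac{p^3+q^3}{2(p+q)} = \frac{p^2-pq+q^2}{2} \le pq,
\]
where the last step uses $q \le p \le 2q$. The same lemma bounds $\Delta h_\Gamma(b)$. Now the assertion follows from \eqref{eq:d-bound}, \eqref{eq:lift}, and the identity $\binom{p+1}{2} + \binom{q+1}{2} + pq = \binom{\delta+1}{2}$.
\smallskip

\emph{Case 3: $H^0(\cF(-p)) \ne 0$.} Let $\alpha > p$ be maximal such that $\cF(1-\alpha)$ has a section $e \ne 0$. Put $\eps = \delta - \alpha$ and $\rho = b+1-\alpha$, so that $e \in \Gamma_\rho$. By the maximality of $\alpha$, the cokernel $\cG$ of $e \colon \cO(\alpha-1) \to \cF$ is torsion-free. We have
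\[
\lambda(\cG) = \eps \ge 0, \qquad \alpha > 2\eps, \qquad \rho \ge \eps + 1.
\]
Let $a_k$ be the integers associated to $\cG$ in Lemma \ref{lem:sections}, and put $\chi(v) = \sum_k \binom{a_k+v+2}{3}$ for $v \ge -1$. Since $\sum_k a_k = \eps$,
\begin{equation}
\label{eq:chi}
\chi(-1) \le \frac{\eps^3}{6} \quad \text{and} \quad \Delta\chi(0) \le \binom{\eps+1}{2}.
\end{equation}
Let $\eta(v)$ be the dimension of the image of $\tJ_{b+v}$ in $H^0(\cG(v))$. Then $0 \le \eta(v) \le \chi(v)$ by Lemma \ref{lem:sections}(a). Hence the sum of the numbers $\Delta\eta(v) - \Delta\chi(v)$ over $0 \le v \le \eps/3$ is at most $\chi(-1)$. So we can fix an integer $v$ in this range such that
\begin{equation}
\label{eq:choice}
\Delta\eta(v) - \Delta\chi(v) \le \frac{\eps^2}{2}.
\end{equation}

We estimate $\psi_{\tJ}(b+v)$ from both sides. The space $\tJ_b$ generates $\cF$ generically, and it has width at least $\delta$ by Lemma \ref{lem:width}(a). Thus, for $i \ge 1$, Lemma \ref{lem:width}(c) gives $\delta(\tJ_{b+i}) \ge \delta + i \rk \cF = (\alpha+i) + \Delta^2\chi(i)$. By Corollary \ref{cor:key}(a),
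\begin{equation}
\label{eq:lower}
\psi_{\tJ}(b+v) \ge \psi_{\tJ}(b) + \binom{\alpha+v+1}{2} - \binom{\alpha+1}{2} + \Delta\chi(v) - \Delta\chi(0).
\end{equation}

Next, put $f = \pi(e) \in R_\rho$ and $b' = b+v-\rho = \alpha+v-1$. Note that $\tJ \cap Re \subset (J:f)\, e$. Hence, if $(J:f)\kr{b'} \subset P \subset R\kr{b'}$, then $\Delta(Pe + \tJ\kr{b+v}) = \Delta(P) + \Delta\eta(v)$. This shows
\begin{equation}
\label{eq:upper}
\psi_{\tJ}(b+v) \le \psi_{J:f}(b') + \Delta\eta(v).
\end{equation}

Replacing $F$ by $f \circ F \in D_{s-\rho}$ replaces $J$ by $J : f$ and $w$ by some number $w'$. The elements of $J_{s-m}$ whose lift lies in $Re$ are multiples of $f$, and they form a subspace of codimension at most $h^0(\cG(s-m-b)) \le \chi(-1)$. Therefore $w' \le w + \eps^3/6$. Since $\max\{0, s-\rho+1-m\} \le b' < b$ and $\delta((J:f)_{b'}) \le b'+1 \le m+1$, the induction hypothesis applies. As $\rho - v > 2\eps/3$, it gives
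\begin{equation}
\label{eq:induction}
\begin{split}
\psi_{J:f}(b') + d & \le \binom{\alpha+v+1}{2} + \frac{6w'}{m-b+3+\rho-v} \\
& \le \binom{\alpha+v+1}{2} + \frac{6w}{m-b+3} + \frac{3\eps^2}{2}.
\end{split}
\end{equation}
Combining Inequalities \eqref{eq:lift}--\eqref{eq:induction}, we obtain
\[
\psi_J(b) + d \le \binom{\alpha+1}{2} + \binom{\eps+1}{2} + 2\eps^2 + \frac{6w}{m-b+3}.
\]
This completes the argument because $2\eps^2 \le \alpha\eps$ and $\alpha + \eps = \delta$.
\end{proof}

\begin{rmk}
If $\eps = 0$ in Case 3, then $f$ is a common factor of $J_b$. Passing from a Gorenstein ideal $I$ to $I : f$ in the presence of a common factor is a device of Migliore, Nagel, and Zanello (see \cite[Lemma 2.4]{MNZ}). The error term allows us to use it when $f$ divides only a large part of $J_b$.
\end{rmk}


\section{Gorenstein rings of codimension four}
\label{sec:four}

We can now prove the main result of the paper.

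\begin{thm}
\label{thm:main}
Let $A$ be a Gorenstein ring of codimension four with $h$-vector $h$. Then the polytopal table of $h$ is defined, that is, $h$ is an SI-sequence, and
\[
\beta_{i,j}(A) \le \pol_{i,j}(h) \quad \text{for all } i,j.
\]
The Betti table of $A$ is obtained from $\pol(h)$ by cancelling entries of the same degree in homological degrees $1$ and $2$, or $2$ and $3$. In particular, $\pol(h)$ is the largest Betti table of a Gorenstein ring of codimension four with $h$-vector $h$.
\end{thm}

We may assume that $A = R/I$, where $I = \Ann F$ and $0 \ne F \in D_s$. For $j \ge 0$, let $U^j$ be the smallest critical submodule of $A\kr{j}$, and let $V^j \subset R_j$ be the preimage of $U^j_1$. Put
\[
\theta_j = j+1-\delta(V^j) \quad \text{and} \quad
\theta_j^+ = \begin{cases} \theta_j & \text{if } \theta_j \le j \\ j+2 & \text{if } \theta_j = j+1. \end{cases}
\]
The results of the last two sections translate into the following statements about these non-negative integers.

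\begin{lem}
\label{lem:theta}
\begin{itemize}
\item[(a)] If $0 \le j \le s/2$, then $\Delta h_A(j) \ge \binom{j+2}{2} - \binom{j+2-\theta_j}{2}$.
\item[(b)] If $j > s/2$, then $\theta_j = 0$.
\item[(c)] If $1 \le j \le s+1$, then $\Delta^2 h_A(j) + \beta_{3,j+2}(A) \le \theta_j + \theta^+_{s+1-j}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $0 \le j \le s+1$, and put $m = s+1-j$ and $W = U^j_0 \circ F \subset D_m$. As $U^j$ is shrinking, it is generated by $U^j_0$. So it is isomorphic to $(W, R_1 \circ W)$.

(a) In the notation of Proposition \ref{prop:inverse}, we have $w = 0$ and $d = -\Delta(U^j)$, and $J\kr{j}$ is the preimage of $U^j$. Since $A\kr{j}/U^j$ is expanding, $\psi_J(j) + d = \Delta h_J(j) - \Delta(U^j) = \Delta h_I(j)$. Hence the proposition, applied with $b = j$, gives
\[
\Delta h_I(j) \le \binom{j+2-\theta_j}{2},
\]
provided that $j \le m$, or that $j = m+1$ and $\theta_j > 0$. This proves (a).

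(b) Let $j = \lfloor s/2 \rfloor + 1$. If $\theta_j > 0$, then the last inequality applies and yields $\Delta h_A(j) > 0$. However, $\Delta h_A(j)$ is zero if $s$ is odd, and it equals $-\Delta h_A(s/2) \le 0$ if $s$ is even. Thus $\theta_j = 0$. For every $i$, multiplication by a linear form is a morphism $A\kr{i} \to A\kr{i+1}$. It maps $U^i$ into $U^{i+1}$ by Lemma \ref{lem:critical}. So $R_1 V^i \subset V^{i+1}$, and Lemma \ref{lem:width} gives $\theta_i = 0$ for all $i \ge j$.

(c) By Equation \eqref{eq:nu-Betti} and Inequality \eqref{eq:subadd}, the left-hand side is at most $\nu(A\kr{j}/U^j) + \nu(U^j)$. Proposition \ref{prop:key} bounds the first summand by $\theta_j$. The dual of $U^j$ is an expanding quotient of $A\kr{m}$, so Lemma \ref{lem:critical}(b) implies $V^m \subset W^\perp$. Now Corollary \ref{cor:key}(b) and Lemma \ref{lem:width} show
\[
\nu(U^j) \le m+2-\delta(R_1 V^m) \le \theta_m^+. \qedhere
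\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S = K[y_1,y_2,y_3]$. Lemma \ref{lem:theta}(a) and $\Delta h_I \ge 0$ give $0 \le g_j \le \dim S_j$. So there is a lexsegment $\fa_j \subset S_j$ of codimension $g_j$. Let $\gamma_j$ be the number of monomials of degree $j$ in $y_1,y_2$ that are not in $\fa_j$, and define $\gamma_j^+$ in the same way as $\theta_j^+$. We claim that
\begin{equation}
\label{eq:theta-gamma}
\theta_j \le \gamma_j \quad \text{for all } j \ge 0.
\end{equation}
If $j > s/2$, this follows from Lemma \ref{lem:theta}(b). Otherwise, consider the monomials of degree $j$ that are not divisible by $y_1^{\theta_j}$. They are the last $\binom{j+2}{2} - \binom{j+2-\theta_j}{2}$ monomials in the lexicographic order. By Lemma \ref{lem:theta}(a), none of them is in $\fa_j$. Exactly $\theta_j$ of them involve only $y_1$ and $y_2$, which proves the claim.

For $j \ge 1$, the space $\fa_j : y_3 = \fa_j : S_1$ is the lexsegment of codimension $g_j - \gamma_j$ in $S_{j-1}$. If $j \le s/2$, then parts (b) and (c) of Lemma \ref{lem:theta} give $g_j - g_{j-1} \le \theta_j \le \gamma_j$, and so $S_1 \fa_{j-1} \subset \fa_j$. If $j > s/2$, then $\fa_j = S_j$. Hence $\fa = \bigoplus_j \fa_j$ is an ideal, and $h$ is an SI-sequence.

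The description of $\fa_j : S_1$ also determines the socle of $S/\fa$ in degree $j-1$. Moreover, for $m \ge 0$, we have $S_1\fa_m : y_3 = \fa_m$, and exactly $\gamma_m^+$ monomials of degree $m+1$ in $y_1,y_2$ lie outside $S_1 \fa_m$. It follows that
\[
\beta_{3,j+2}(S/\fa) = g_{j-1} - g_j + \gamma_j \quad \text{and} \quad \beta_{1,m+1}(S/\fa) = g_m - g_{m+1} + \gamma_m^+.
\]
By the symmetry of $h$, we have $\Delta h_A(j) = g_j - g_{s+1-j}$ for all $j$. Let $1 \le j \le s+1$ and $m = s+1-j$. Then Lemma \ref{lem:theta}(c) and Inequality \eqref{eq:theta-gamma} yield
\begin{align*}
\beta_{3,j+2}(A) & \le \gamma_j + \gamma_m^+ - (g_j - g_m) + (g_{j-1} - g_{m+1}) \\
& = \beta_{3,j+2}(S/\fa) + \beta_{1,m+1}(S/\fa) \ = \ \pol_{3,j+2}(h).
\end{align*}
For all other $j$, we have $A_{j-1} = 0$, and so $\beta_{3,j+2}(A) = 0$.

Consider the differences $e_{i,j} = \pol_{i,j}(h) - \beta_{i,j}(A)$. They vanish if $i = 0$ or $i = 4$. We have shown $e_{3,j} \ge 0$, and the self-duality of both tables gives $e_{1,j} \ge 0$. In terms of the generating functions $g(z)$ and $h(z)$,
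\[
\sum_{i,j} (-1)^i \pol_{i,j}(h)\, z^j = (1-z)^3 \big(g(z) - z^{s+1} g(z^{-1})\big) = (1-z)^4 h(z).
\]
The Betti numbers of $A$ have the same alternating sum. Therefore $e_{2,j} = e_{1,j} + e_{3,j}$, which proves the bound and the statement on cancellations. The bound is attained by Theorem \ref{thm:MN}.
\end{proof}

Our first application does not mention the Hilbert function. Recall that $s$ is the Castelnuovo-Mumford regularity of $A$.

\begin{cor}
\label{cor:total}
The defining ideal of a Gorenstein ring of codimension four and regularity $s$ has at most $(\lfloor s/2 \rfloor + 2)^2$ minimal generators. This bound is attained for every $s$.
\end{cor}

\begin{proof}
Put $t = \lfloor s/2 \rfloor$. By Theorem \ref{thm:main}, we have to count the minimal generators of $\fa$ and the monomials in the socle of $S/\fa$. In either set, no two monomials differ by a power of $y_3$. Their degrees are at most $t+1$ and $t$, respectively. Hence the total is at most $\binom{t+3}{2} + \binom{t+2}{2} = (t+2)^2$. Equality holds for the polytopal table with $\fa = (y_1,y_2,y_3)^{t+1}$.
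\end{proof}

If the polytopal table admits no cancellation, then the $h$-vector determines the Betti table. This happens for the $h$-vectors considered in \cite[Section 5]{NS}. As there, we denote by $\pi_{(d_0,\ldots,d_4)}$ the pure diagram with entries $\prod_{k \ne i} |d_i - d_k|^{-1}$ in the positions $(i,d_i)$.

\begin{cor}
\label{cor:BS}
Let $t \ge 1$ and $s \ge 2t+2$. Let $A$ be a Gorenstein ring of codimension four whose $h$-vector is given by $h_j = \binom{\min\{j,\,t,\,s-j\}+3}{3}$. Then $\beta(A) = \pol(h)$, and its Boij-S\"oderberg decomposition is
\[
\beta(A) = \frac{(t+3)!}{t!} \Big[ (s+1-t)(\pi_{\sigma_1} + \pi_{\sigma_4}) + (s+1-2t)(\pi_{\sigma_2} + \pi_{\sigma_3}) \Big],
\]
where, with $t' = s-t$,
\begin{align*}
\sigma_1 & = (0,t+1,t+2,t+3,s+4), & \sigma_2 & = (0,t+1,t+2,t'+3,s+4), \\
\sigma_3 & = (0,t+1,t'+2,t'+3,s+4), & \sigma_4 & = (0,t'+1,t'+2,t'+3,s+4).
\end{align*}
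\end{cor}

\begin{proof}
Here $\fa = (y_1,y_2,y_3)^{t+1}$ has a linear resolution. Hence, for $1 \le i \le 3$, the entry $\pol_{i,j}(h)$ is zero unless $j-i \in \{t,t'\}$. Since $t' \ge t+2$, nothing can cancel. The decomposition of this table is \cite[Theorem 5.4]{NS}.
\end{proof}

A ring without the weak Lefschetz property can have the largest Betti table.

\begin{eg}
Consider Ikeda's ring (see \cite{Ik}). With variables $x,y,u,v$ and capital letters for the dual monomial basis, it is $A = R/I$, where $I = \Ann F$ and
\[
F = XU^3V + YUV^3 + X^2Y^3.
\]
Its $h$-vector is $(1,4,10,10,4,1)$. The derivatives of $F$ include the four cubic monomials in $U,V$, which have only three independent first derivatives. So $A\kr{3}$ is not expanding, and no linear form maps $A_2$ injectively to $A_3$. The cubics in $I$ are spanned by $(x,y)^2(u,v)$, $x^3$, $xv^2$, $yu^2$, and $xu^2-yv^2$. Their multiples have codimension ten in $R_4$. Thus $I$ has ten cubic and six quartic minimal generators. These are the numbers allowed by Theorem \ref{thm:main}, and so
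\[
\beta(A) = \pol(h) = \begin{array}{c|ccccc}
 & 0 & 1 & 2 & 3 & 4 \\
\hline
0 & 1 & \cdot & \cdot & \cdot & \cdot \\
1 & \cdot & \cdot & \cdot & \cdot & \cdot \\
2 & \cdot & 10 & 15 & 6 & \cdot \\
3 & \cdot & 6 & 15 & 10 & \cdot \\
4 & \cdot & \cdot & \cdot & \cdot & \cdot \\
5 & \cdot & \cdot & \cdot & \cdot & 1
\end{array}\ .
\]
\end{eg}


\section{Gorenstein rings of codimension five}
\label{sec:five}

In codimension five there are Gorenstein $h$-vectors that are not SI-sequences (see \cite{BI}). One might still hope for a largest Betti table, at least for SI-sequences. We show that it need not exist.

\begin{thm}
\label{thm:five}
The sequence
\[
h = (1,5,12,22,35,51,70,90,90,90,70,51,35,22,12,5,1)
\]
is an SI-sequence. Among the Gorenstein rings of codimension five with $h$-vector $h$,
\begin{itemize}
\item[(a)] there is one with $\beta_{2,3} \ge 3$ and $\beta_{4,6} \ge 1$;
\item[(b)] there is one with $\beta_{1,9} \ge 1$;
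\item[(c)] there is none that satisfies all three inequalities.
\end{itemize}
In particular, the set of their Betti tables has no largest element.
\end{thm}

\begin{proof}
We have $s = 16$ and $g = (1,4,7,10,13,16,19,20)$. This is the Hilbert function of a quotient of the coordinate ring of a twisted cubic. So $h$ is an SI-sequence by Macaulay's theorem.
\smallskip

(a) The lexsegment ideal $\fa \subset K[y_1,\ldots,y_4]$ has $\fa_2 = y_1 \cdot \langle y_1,y_2,y_3 \rangle$, and $\fa_3$ consists of all multiples of $y_1$. Its quadrics have three linear syzygies, and $y_1y_4$ is in the socle of the quotient. Now apply Theorem \ref{thm:MN}.
\smallskip

(b) Choose two sets of $27$ general points in $\PP^2$. For $k = 1,2$, let $G_k$ be the functional on $K[x,y,z]_{15}$ that sums the values at chosen coordinate vectors of the points in the $k$-th set. Put $B = K[x,y,z]/\Ann(G_1,G_2)$. Either set imposes independent conditions on sextics and lies on no quintic, and all $54$ points impose independent conditions on forms of degree nine. It follows that $h_B(j) = \min\{\binom{j+2}{2},54\}$ if $j \le 9$, and $h_B(j) = 2\binom{17-j}{2}$ if $10 \le j \le 16$.

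Let $A$ be the quotient of $K[x,y,z,u,v]$ by the annihilator of $UG_1 + VG_2$. This is the trivial extension of $B$ by its canonical module, so $h_A(j) = h_B(j) + h_B(16-j) = h_j$. Its defining ideal is bigraded, and the part of degree zero in $u,v$ is $\Ann(G_1,G_2)$. The latter ideal has initial degree nine. Thus $\beta_{1,9}(A) \ge 1$.
\smallskip

(c) Let $\tR$ be a polynomial ring in five variables, and let $A = \tR/I$ be an artinian Gorenstein ring with $h$-vector $h$ such that $\beta_{2,3}(A) \ge 3$ and $\beta_{4,6}(A) \ge 1$. We show in three steps that $\beta_{1,9}(A) = 0$.
\smallskip

\emph{Step 1.} We reduce to four variables. We have $\dim I_2 = 3$, $\dim I_3 = 13$, and $\dim \tR_1 I_2 \le 12$. Suppose that $I_2$ has no common factor. Then it has a basis $q_1,q_2,q_3$ such that $q_1,q_2$ is a regular sequence. The ideal $(q_1,q_2) : q_3$ has height two, so it contains at most two independent linear forms. This gives $\dim \tR_1 I_2 \ge 13$, a contradiction. Hence $I_2$ generates an ideal $\ell\fp$, where $\ell$ is a linear form and $\fp$ is generated by three independent linear forms. Moreover, $I$ has exactly one cubic minimal generator $r$.

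The number $\beta_{4,6}(A)$ depends only on $I_2$ and $I_3$. If $\ell$ does not divide $r$, then $\ell\fp : r \subset (\ell)$, and the exact sequence
\[
0 \to \big(\tR/(\ell\fp : r)\big)(-3) \to \tR/\ell\fp \to \tR/(\ell\fp,r) \to 0
\]
shows $\beta_{4,6}(A) = 0$. Therefore $r = \ell q$ for a quadric $q \notin \fp$. So $I : \ell$ contains the saturated ideal $I_Z = \fp + (q)$ of a scheme $Z$ of length two. The ring $\tR/(I:\ell)$ is Gorenstein of socle degree $15$. It has dimension two in degree $1$, and thus also in degree $14$. We conclude that $I : \ell$ and $I_Z$ agree up to degree $14$.

Write $\tR = R[\ell]$ and $A/\ell A = R/\fb$. Since $\ell A \cong (\tR/(I:\ell))(-1)$, we get
\[
h_{R/\fb}(7) = h_{R/\fb}(8) = h_{R/\fb}(9) = 88 \quad \text{and} \quad \beta_{1,9}(A) \le \beta_{1,9}(R/\fb).
\]

\emph{Step 2.} We claim that $\delta(R_1\fb_8) = 10$. Otherwise, $R_1 \fb_8$ has a model $\cE$ with $\lambda(\cE) \le 9$. The space $\fb_8$ has dimension $77$. It lifts to $H^0(\cE(-1))$ and generates $\cE(-1)$. So the integers $a_k$ that Lemma \ref{lem:sections} associates to $\cE$ are at least two. If $\rk \cE \ge 2$, that lemma gives $h^0(\cE(-1)) \le \binom{8}{3} + \binom{3}{3} = 57$, which is absurd. Hence $\cE$ has rank one and degree at most eight. Thus a form $f \in R$ of some degree $k \ge 1$ divides all elements of $\fb$ of degree at most eight.

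Up to degree eight, $A/fA$ is an extension of $R/(f)$ by a quotient of $\ell A$. Therefore $\Delta h_{A/fA}(8) \ge 9 - 2 = 7$. Next, write $I = \Ann F$. Then $h_{fA}(j+k)$ is the rank of the bilinear form $(a,a') \mapsto F(faa')$ on $\tR_j \times \tR_{16-k-j}$. Let $h'(j)$ be the rank of its restriction to $R_j \times R_{16-k-j}$. The rows indexed by multiples of $\ell$ have rank at most two, and so do the columns indexed by multiples of $\ell$. Hence $0 \le h_{fA}(j+k) - h'(j) \le 4$. Now $h'$ is zero or the Hilbert function of a Gorenstein quotient of $R$ with socle degree $16-k$. So $\Delta h'(8-k) \ge 0$ by Lemma \ref{lem:theta}(a), and thus $\Delta h_{fA}(8) \ge -4$. We obtain $\Delta h_A(8) \ge 3$, contradicting $h_7 = h_8$.
\smallskip

\emph{Step 3.} Consider the Kronecker module $T = (0 :_A \ell)\kr{9} = (I_Z/I)\kr{9}$ over $R$. By Gorenstein duality, it is isomorphic to $(\fb_8^\perp,\fb_7^\perp) \subset (D_8,D_7)$. So Equation \eqref{eq:flat-dual} and Step 1 give
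\[
\nu(T) = \beta_{1,9}(R/\fb).
\]
Let $U$ be the largest critical submodule of $T$. Since $U_0^\perp \supset \fb_8$, Corollary \ref{cor:key}(b) and Step 2 yield $\nu(U) \le 0$.

Let $\Gamma \subset R$ be the saturated ideal of the possibly empty scheme $Z \cap \{\ell = 0\}$. From degree two on, it agrees with the image of $I_Z$ in $R$, and $\Delta^2 h_\Gamma(9) = 10$. There is a surjection $T \to \Gamma\kr{9}/\fb\kr{9}$ whose kernel is isomorphic to $((I_Z : \ell)/I_Z)\kr{8}$. A general linear form acts bijectively on this kernel, so it is contained in $U$ by Lemma \ref{lem:critical}(c). Hence the expanding module $T/U$ has the form $\Gamma\kr{9}/P$ with $P_1 \supset R_1\fb_8$. Proposition \ref{prop:key} and Step 2 give $\nu(T/U) \le 0$. By Inequality \eqref{eq:subadd}, it follows that $\beta_{1,9}(A) \le \nu(T) \le 0$.
\end{proof}

\begin{rmk}
Trivial extensions were first used to construct unusual Gorenstein $h$-vectors by Stanley \cite{St}. The ring in (b) is a variant of the example of Bernstein and Iarrobino \cite{BI}, whose $h$-vector has the middle entries $91,90,91$.
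\end{rmk}

We end with the larger codimensions.

\begin{eg}
Let $c > 5$. Adding $c-5$ new variables to the polynomial ring and to the ideal leaves $\beta_{1,9}$ unchanged, turns $\beta_{4,6}$ into $\beta_{c-1,c+1}$, and increases $\beta_{2,3}$ by $3(c-5)$. Every artinian Gorenstein ring of codimension $c$ with the above $h$-vector arises in this way. Hence $h$ has no largest Betti table in codimension $c$ either.

The polytopal bound also fails for ideals without linear forms. Add the sixteenth powers of $c-5$ new dual variables to $UG_1 + VG_2$. The $h$-vector of the resulting Gorenstein ring is the SI-sequence with $g = (1,c-1,7,10,13,16,19,20)$. Since $g_8 = 0$, its polytopal table has $\pol_{1,9} = 0$. However, all elements of the defining ideal of degree at most eight vanish on the plane with coordinates $x,y,z$. So the form of degree nine in $\Ann(G_1,G_2)$ is still a minimal generator.
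\end{eg}


\end{document}
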